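\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\red}{\operatorname{red}}

\title{Integral simplicial coalgebras: group-like elements and full faithfulness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend a theorem of Goerss from fields to the integers: the chains functor embeds the homotopy theory of all pointed connected spaces fully faithfully in that of split flat simplicial cocommutative coalgebras over $\Z$, and we determine its image. We also show that fullness fails over $\Z$ once non-split coalgebras are admitted, and that over a suitable ring of algebraic numbers it holds for all locally finite flat coalgebras.
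\end{abstract}

\section{Introduction}

The chains on a simplicial set form a simplicial cocommutative coalgebra, with comultiplication induced by the diagonal. One would like this construction to preserve the whole of homotopy theory, including the maps between spaces and the homotopies between those maps. Over an algebraically closed field $k$, Goerss \cite{Go} proved that it is homotopically fully faithful on spaces localized at $k$-homology. Raptis and Rivera \cite{RR} obtained a version which retains the fundamental group, by taking as weak equivalences the maps that induce quasi-isomorphisms of cobar constructions. A field sees only one characteristic, however, and Raptis \cite{Ra} asked for an integral form of Goerss's theorem.

The purpose of this paper is to give one which applies to every pointed connected space. Call a flat coalgebra over $\Z$ \emph{split} if the simple subcoalgebras of its rationalization are one-dimensional. We prove that the integral chains functor is fully faithful, as a functor of $\infty$-categories, from pointed connected spaces to connected split flat simplicial coalgebras with the cobar equivalences inverted. There is no hypothesis on the fundamental group and no finiteness hypothesis. We characterize the essential image, and we show that the word `split' cannot be deleted. It can be deleted after replacing $\Z$ by a ring of algebraic numbers which, like $\Z$, has exactly one prime of each residue characteristic.

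Several other integral models are known. Mandell \cite{Ma} showed that integral $E_\infty$-cochains are faithful, but not full, on nilpotent spaces of finite type. Fully faithful models were found by Yuan \cite{Yu} for finite simply connected spaces, and by Horel \cite{Ho} and Antieau \cite{An} for nilpotent spaces of finite type. Finiteness hypotheses are avoided by Blomquist and Harper \cite{BH}, who describe simply connected spaces as coalgebras over a comonad, and by Bachmann and Burklund \cite{BB}, who treat $p$-complete nilpotent spaces. Arbitrary fundamental groups appear in the work of Rivera, Wierstra and Zeinalian \cite{RWZ}. They study when two spaces have equivalent simplicial coalgebras, and they point to a fully faithful integral model as a further aim. The work closest to ours is that of Stelzer \cite{St}. He takes up Raptis's question for $R$-local homotopy theory, with $R$ a principal ideal domain, by extending the structure theory over fields to pure pointed coalgebras. Here the spaces are not localized and no purity condition is imposed. To our knowledge, none of the earlier integral models is fully faithful on all connected homotopy types.

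Our starting point is the method of Chuang, Lazarev and Mannan \cite{CLM}. They decompose a cocommutative coalgebra over a field into local pieces, observe that a morphism carries each piece into a single piece, and make the set indexing the pieces part of the homotopical data. Over $\Z$ there is no such decomposition, because distinct group-like elements may become equal modulo a prime. We therefore decompose the coalgebra over every residue field at once. In place of one indexing set we obtain a diagram of them: a generic set, with a surjection onto a set for each prime.

In \S\ref{flatsec} we construct this diagram. The main point is that the construction has an explicit right adjoint. Every such diagram is realized by a flat coalgebra, usually not a projective one, whose fibres are spanned by the given sets.

In \S\ref{weaksec} we show that each set in the diagram is homotopy invariant in the sense appropriate to its characteristic. This is Goerss's retract argument, in the form used in \cite{RR}.

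Next, in \S\ref{mapsec}, we apply the right adjoint to the diagram formed by a space and its fibrewise $p$-completions. Sullivan's arithmetic square shows that the resulting coalgebra computes mapping spaces, and full faithfulness follows (Theorem \ref{main}). The arithmetic square plays a related role in \cite{Ma}. The same proof gives a statement for unpointed nilpotent spaces and ordinary quasi-isomorphisms. In \S\ref{imagesec} we identify the coalgebras which come from spaces (Theorem \ref{image}).

Finally, in \S\ref{nonsplitsec}, we use a non-split coalgebra to construct a morphism between integral chain coalgebras which is not induced by a map of spaces (Theorem \ref{notfull}). We do not compute all mapping spaces in the non-split category. No model structure on coalgebras is needed anywhere.

\section{Flat coalgebras}\label{flatsec}

Throughout, $\Lambda$ is a subring of $\overline\Q$ such that, for every prime $p$, the ring $\Lambda_{(p)}=\Lambda\otimes\Z_{(p)}$ is a valuation ring in which $p$ is not a unit. We write $k_p$ for its residue field and $k_0$ for the field $\Lambda\otimes\Q$. The letter $v$ stands for $0$ or a prime, and $\F_0$ means $\Q$. A $\Lambda$-module $M$ is flat if and only if it is torsion-free, and then $M=\bigcap_pM_{(p)}$ inside $M\otimes\Q$. All coalgebras are counital and cocommutative.

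The first example is $\Lambda=\Z$. For the second, choose for each $p$ a valuation ring $\mathcal O_p$ of $\overline\Q$ lying over $p$, and put
\[
\mathcal O=\bigcap_p\mathcal O_p .
\]
If $x\in\mathcal O_p$, then $p^amx$ is an algebraic integer for some $a$ and some integer $m$ prime to $p$, and so $mx\in\mathcal O$. Thus $\mathcal O_{(p)}=\mathcal O_p$. For this ring all the fields $k_v$ are algebraically closed.

A coalgebra $C$ over a field $k$ is \emph{split} (or pointed) if its simple subcoalgebras are one-dimensional. This is automatic when $k$ is algebraically closed. Let $G(C)$ be the set of group-like elements. The following is the dual of the decomposition in \cite[\S2]{CLM}. In the ungraded case it is classical over any field \cite[Chapter VIII]{Sw}.

\begin{lemma}\label{field}
A split coalgebra over $k$ is a direct sum $C=\bigoplus_{g\in G(C)}C_g$ of subcoalgebras with $G(C_g)=\{g\}$. A morphism $f\colon C\to C'$ of split coalgebras carries $C_g$ into $C'_{f(g)}$. Consequently the inclusion $k[G(C)]\to C$ has a natural coalgebra retraction $\rho$, given by $\rho(c)=\epsilon(c)g$ for $c\in C_g$.
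\end{lemma}

\begin{proof}
The coalgebra $C$ is the union of its finite-dimensional subcoalgebras. The dual of each is a finite product of local algebras with residue field $k$. A homomorphism from such a product to a local algebra factors through exactly one factor.
\end{proof}

\begin{definition}
A flat $\Lambda$-coalgebra $C$ is \emph{locally finite} if it is the union of subcoalgebras which are finitely generated as modules. It is \emph{split} if $C\otimes_\Lambda k_0$ is split. Let $\mathcal V_\Lambda$ be the category of split, locally finite, flat $\Lambda$-coalgebras.
\end{definition}

\begin{lemma}\label{locfin}
Every flat coalgebra over $\Z$ is locally finite.
\end{lemma}

\begin{proof}
By \cite[\S1.5]{Se}, each element lies in a subcomodule which is finitely generated, and hence free, over $\Z$. Choose a basis $e_j$ of it and write $\Delta e_j=\sum_ie_i\otimes c_{ij}$. Then $\Delta c_{ij}=\sum_lc_{il}\otimes c_{lj}$ and $e_j=\sum_i\epsilon(e_i)c_{ij}$. So the $c_{ij}$ span a subcoalgebra containing the given element.
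\end{proof}

Thus $\mathcal V_\Z$ consists of all split flat coalgebras, and $\mathcal V_{\mathcal O}$ of all locally finite flat coalgebras.

Lemma \ref{field} has no direct analogue over $\Z$. Consider the coalgebra with basis $g,h$, where $g$ is group-like, $\epsilon(h)=0$ and
\[
\Delta h=g\otimes h+h\otimes g+p\,h\otimes h .
\]
Its group-like elements are $g$ and $g+ph$. They agree modulo $p$, and their span is not a direct summand. We keep track of such coincidences by setting $G^v(C)=G(C\otimes_\Lambda k_v)$.

\begin{lemma}\label{special}
Let $C\in\mathcal V_\Lambda$ and let $p$ be a prime.

\noindent i) The set $G^0(C)$ is contained in $C$.

\noindent ii) The coalgebra $C\otimes_\Lambda k_p$ is split, and reduction $G^0(C)\to G^p(C)$ is surjective.

\noindent iii) The composite $C\otimes_\Lambda k_0\stackrel{\rho}{\to}k_0[G^0(C)]\to k_0[G^p(C)]$ carries $C_{(p)}$ into $\Lambda_{(p)}[G^p(C)]$. Its reduction is the retraction $\rho$ of $C\otimes_\Lambda k_p$.
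\end{lemma}

\begin{proof}
Suppose first that $C$ is finitely generated. Then $C_{(p)}$ is free of finite rank over $\Lambda_{(p)}$. Let $R$ be its dual algebra. An element $g\in G^0(C)$ is a homomorphism $R\to k_0$. It takes values in $\Lambda_{(p)}$, since that ring is integrally closed. Hence $g\in C_{(p)}$ for every $p$, which gives (i).

Let $I_g\subset R$ be the kernel of $g$, so that $R/I_g=\Lambda_{(p)}$, and let $\bar g\colon R\to k_p$ be the reduction of $g$. As $C$ is split, $\prod_gI_g^N=0$ for some $N$. Every maximal ideal of $R$ therefore contains some $I_g$, and so equals $\ker\bar g$. This proves (ii).

The only maximal ideal containing $I_g$ is $\ker\bar g$. So the ideals $J_s=\prod_{\bar g=s}I_g^N$, for $s\in G^p(C)$, are pairwise comaximal with zero product, and $R$ is the product of the local rings $R/J_s$. Dually $C_{(p)}=\bigoplus_sC_s$. The generic fibre of $C_s$ is the sum of the local pieces indexed by those $g$ with $\bar g=s$, and its special fibre is the local piece indexed by $s$. The composite in (iii) thus sends $c\in C_s$ to $\epsilon(c)s$, and (iii) follows.

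In general $C$ is a filtered union of finitely generated subcoalgebras $D\in\mathcal V_\Lambda$, and $C\otimes_\Lambda k_v$ is the filtered colimit of the $D\otimes_\Lambda k_v$. The functor $G$ commutes with filtered colimits. A colimit of split coalgebras is split, being a quotient of their direct sum. Since $\rho$ is natural, all three statements pass to $C$.
\end{proof}

\begin{definition}
A \emph{specialization diagram}, or simply a \emph{diagram}, $S$ consists of a set $S^0$ and, for each prime $p$, a surjection $S^0\to S^p$. A morphism is a compatible family of maps $S^v\to T^v$. For a set $X$, we write $\underline X$ for the diagram in which every surjection is the identity of $X$.
\end{definition}

By Lemma \ref{special}, the sets $G^v(C)$ form a diagram $\mathbf G(C)$. In the other direction, we define an abelian group $E(S)$ by the exact sequence
\begin{equation}\label{defE}
0\to E(S)\to\Q[S^0]\to\bigoplus_p(\Q/\Z_{(p)})[S^p]\to0 .
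\end{equation}
The right-hand map is onto: if $s\in S^p$ has preimage $\tilde s\in S^0$, then $p^{-j}\tilde s$ maps to $p^{-j}s$ in the $p$-th summand and to zero in the others. Put $E_\Lambda(S)=\Lambda\otimes E(S)$.

\begin{lemma}\label{Efibres}
The module $E_\Lambda(S)$ is a coalgebra in $\mathcal V_\Lambda$, with $E_\Lambda(S)\otimes_\Lambda k_v=k_v[S^v]$ for every $v$. Its localization at $p$ is the preimage of $\Lambda_{(p)}[S^p]$ in $k_0[S^0]$. We have $\mathbf G(E_\Lambda(S))=S$ and $E_\Lambda(\underline X)=\Lambda[X]$.
\end{lemma}

\begin{proof}
Localizing (\ref{defE}) shows that $E(S)\otimes\Q=\Q[S^0]$ and that $E(S)_{(p)}$ is the preimage of $\Z_{(p)}[S^p]$. A section of $S^0\to S^p$ gives
\[
E(S)_{(p)}=\Z_{(p)}[S^p]\oplus I,\qquad I=\ker\bigl(\Q[S^0]\to\Q[S^p]\bigr),
\]
where $I$ is a rational vector space. It follows that $E(S)_{(p)}\otimes E(S)_{(p)}$ is the preimage of $\Z_{(p)}[S^p\times S^p]$ in $\Q[S^0\times S^0]$. This preimage contains $\Delta E(S)_{(p)}$, and the counit sends $E(S)_{(p)}$ into $\Z_{(p)}$. Intersecting over all $p$, we see that $E(S)$ is a coalgebra over $\Z$. It is locally finite by Lemma \ref{locfin}, and hence so is $E_\Lambda(S)$.

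The statements about fibres and localizations follow on tensoring the displayed splitting with $k_p$ and with $\Lambda$. The last two statements are then immediate.
\end{proof}

We arrive at the integral substitute for Lemma \ref{field}.

\begin{theorem}\label{adjoint}
For $C\in\mathcal V_\Lambda$ and a diagram $S$, the functor $\mathbf G$ induces a bijection
\[
\Hom(C,E_\Lambda(S))\cong\Hom(\mathbf G(C),S).
\]
The fibre over $k_v$ of the unit $C\to E_\Lambda(\mathbf G(C))$ is the retraction $\rho$.
\end{theorem}

\begin{proof}
Suppose that a morphism $C\to E_\Lambda(S)$ induces $f\colon\mathbf G(C)\to S$. By the naturality of $\rho$, its generic fibre is $k_0[f^0]\circ\rho$. So the morphism is determined by $f$.

Conversely let $f$ be given, and consider the coalgebra map $k_0[f^0]\circ\rho$. Its composite with $k_0[S^0]\to k_0[S^p]$ is the map of Lemma \ref{special}(iii) followed by $k_0[f^p]$. By Lemma \ref{Efibres} it therefore takes $C$ into $E_\Lambda(S)_{(p)}$ for every $p$, and hence into $E_\Lambda(S)$. The resulting morphism induces $f^0$ on $G^0(C)$. It then induces $f^p$ on $G^p(C)$, because $G^0(C)\to G^p(C)$ is onto. The last assertion is Lemma \ref{special}(iii).
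\end{proof}

\section{Weak equivalences}\label{weaksec}

From now on we apply $\mathbf G$ and $E_\Lambda$ degreewise to simplicial objects, and we write $RX$ for the chains on a simplicial set $X$ over a ring $R$. A simplicial $R$-coalgebra $C$ is \emph{connected} if $C_0=R$. Its normalized chains $NC$ then form a connected dg coalgebra under the Alexander--Whitney coproduct. Let $\Omega C$ be the cobar construction of $NC$.

\begin{definition}[\cite{RWZ,RR}]
A morphism $f$ of connected flat simplicial coalgebras is a \emph{weak equivalence} if $\Omega f$ is a quasi-isomorphism. Let $\mathcal C_\Lambda$ be the category of connected simplicial objects of $\mathcal V_\Lambda$.
\end{definition}

The complex $\Omega C$ is non-negatively graded and degreewise flat, and it commutes with extension of scalars. Hence every extension of scalars preserves weak equivalences. Conversely, a morphism over $\Z$ is a weak equivalence if it becomes one over every $\F_v$.

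For a reduced simplicial set $X$, let $\tau X$ be the monoid generated by the edges, with the relations given by the degenerate edge and the $2$-simplices. Its group completion is $\pi_1X$, and it is a group when $X$ is a Kan complex. For a dg $\Omega C$-module $M$, let $NC\otimes_\iota M$ be the twisted tensor product. We use the following known facts.

\medskip
\noindent (a) There is a natural isomorphism $H_0\Omega(RX)\cong R[\tau X]$, and $N(RX)\otimes_\iota R[\pi_1X]$ is the normalized chain complex of the universal cover $\widetilde X$. For any $C$, the complex $NC\otimes_\iota\Omega C$ is a resolution of $R$.

\medskip
\noindent (b) If $C\to C'$ is a weak equivalence and $M$ is a dg $\Omega C'$-module, then $NC\otimes_\iota M\to NC'\otimes_\iota M$ is a quasi-isomorphism \cite[\S2.3]{RWZ}.

\medskip
\noindent (c) If $\tau X$ is a group, then $\Omega(RX)$ is naturally quasi-isomorphic to the $R$-chains on the loop space of $X$ \cite{RZ,CHL}.

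\begin{definition}
A map of pointed connected spaces is a \emph{$v$-equivalence} if it induces isomorphisms on fundamental groups and on the $\F_v$-homology of universal covers.
\end{definition}

The next lemma is known, cf.\ \cite{RWZ,RR}.

\begin{lemma}\label{cobar}
Let $k$ be a field of characteristic $v$ and let $f\colon X\to X'$ be a map of reduced simplicial sets. If $kf$ is a weak equivalence, then $\tau f$ is an isomorphism and $f$ is a $v$-equivalence. Conversely, if $\tau X$ and $\tau X'$ are groups and $f$ is a $v$-equivalence, then $kf$ is a weak equivalence.
\end{lemma}

\begin{proof}
If $kf$ is a weak equivalence, then $k[\tau f]$ is an isomorphism by (a). So $\tau f$ and $\pi_1f$ are isomorphisms. Now apply (b) with $M=k[\pi_1X']$.

For the converse, the loop space of $X$ has components indexed by $\pi_1X$, each equivalent to the loop space of $\widetilde X$. A $k$-homology equivalence of simply connected spaces induces one of loop spaces, so (c) applies.
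\end{proof}

\begin{proposition}\label{invariant}
If $f$ is a weak equivalence in $\mathcal C_\Lambda$, then $k_vG^v(f)$ is a weak equivalence for every $v$. In particular $G^v(f)$ is a $v$-equivalence.
\end{proposition}

\begin{proof}
The map $f\otimes_\Lambda k_v$ is a weak equivalence of split simplicial coalgebras over a field. By Lemma \ref{field}, $k_vG^v(f)$ is a retract of it, and so is a weak equivalence. Now use Lemma \ref{cobar}.
\end{proof}

We call a simplicial diagram $S$ \emph{reduced} if all the $S^v$ are reduced. In that case $E_\Lambda(S)\in\mathcal C_\Lambda$.

\begin{proposition}\label{Eweak}
Let $S\to T$ be a map of reduced diagrams such that all the monoids $\tau S^v$ and $\tau T^v$ are groups. If each $S^v\to T^v$ is a $v$-equivalence, then $E_\Lambda(S)\to E_\Lambda(T)$ is a weak equivalence.
\end{proposition}

\begin{proof}
By Lemmas \ref{Efibres} and \ref{cobar}, the map $E(S)\to E(T)$ becomes a weak equivalence over every $\F_v$. So it is a weak equivalence over $\Z$, and hence over $\Lambda$.
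\end{proof}

\section{Mapping spaces}\label{mapsec}

For a category $\mathcal A$ with weak equivalences, let $\mathcal A_\infty$ be the $\infty$-category obtained by inverting them, formed in a larger universe if necessary. Let $\mathcal K$ be the category of reduced Kan complexes with the weak homotopy equivalences. Then $\mathcal K_\infty$ is the $\infty$-category of pointed connected spaces. By Proposition \ref{Eweak}, applied to constant diagrams, the chains functor $\mathcal K\to\mathcal C_\Lambda$ preserves weak equivalences.

\begin{theorem}\label{main}
The chains functor $\mathcal K_\infty\to(\mathcal C_\Lambda)_\infty$ is fully faithful. That is, for all reduced Kan complexes $X$ and $Y$ it induces an equivalence
\[
\Map_*(X,Y)\simeq\Map_{(\mathcal C_\Lambda)_\infty}(\Lambda X,\Lambda Y).
\]
\end{theorem}

We prove this through a sequence of lemmas. The first is a standard way of recognizing mapping spaces.

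\begin{lemma}\label{resolution}
Let $Z_\bullet$ be a simplicial object of $\mathcal A$ whose structure maps are weak equivalences. Suppose that $A\mapsto\Hom(A,Z_\bullet)$ takes weak equivalences to weak homotopy equivalences. Then, for every $A$, the canonical map
\[
|\Hom(A,Z_\bullet)|\to|\Map_{\mathcal A_\infty}(A,Z_\bullet)|\simeq\Map_{\mathcal A_\infty}(A,Z_0)
\]
is an equivalence.
\end{lemma}

\begin{proof}
Let $\gamma\colon\mathcal A\to\mathcal A_\infty$ be the localization. On presheaves of spaces, $\gamma^*$ is fully faithful, and its image consists of the presheaves which invert weak equivalences. Its left adjoint $\gamma_!$ sends the presheaf represented by $Z$ to that represented by $\gamma Z$. Let $F$ be the colimit of the presheaves represented by the $Z_n$. Then $\gamma_!F$ is represented by $\gamma Z_0$, and the map in question is the unit $F\to\gamma^*\gamma_!F$. It is an equivalence because $F$ lies in the image of $\gamma^*$.
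\end{proof}

Let $Y$ be a pointed connected space with fundamental group $\pi$. We write $Y\to L_vY$ for the fibrewise $\F_v$-homology localization of $Y\to B\pi$ \cite{Bo,BK}. This map is a $v$-equivalence. The universal cover of $L_vY$ is the rationalization of $\widetilde Y$ if $v=0$, and its $p$-completion if $v=p$.

Let $\widehat Y$ be the homotopy fibre product over $B\pi$ of all the $L_pY$. For a nilpotent space, the square formed by the space, the product of its $p$-completions, and the rationalizations of these two is homotopy cartesian \cite{DDK}. Applying this to the fibres over $B\pi$, we get a homotopy cartesian square
\begin{equation}\label{square}
\begin{CD}
Y@>>>\widehat Y\\
@VVV@VVV\\
L_0Y@>>>L_0\widehat Y.
\end{CD}
\end{equation}

\begin{lemma}\label{local}
Let $A\to B$ be a $v$-equivalence. Let $Z$ be a pointed connected space whose universal cover is local for $\F_v$-homology. Then $\Map_*(B,Z)\to\Map_*(A,Z)$ is an equivalence.
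\end{lemma}

\begin{proof}
Put $\Gamma=\pi_1A=\pi_1B$. Both spaces map to the discrete set $\Hom(\Gamma,\pi_1Z)$. Over a given homomorphism, the fibre of $\Map_*(B,Z)$ is the homotopy fibre of evaluation at the base point,
\[
\Map(\widetilde B,\widetilde Z)^{h\Gamma}\to\widetilde Z,
\]
and similarly for $A$. The map $\Map(\widetilde B,\widetilde Z)\to\Map(\widetilde A,\widetilde Z)$ is an equivalence because $\widetilde Z$ is local. It remains one on homotopy fixed points.
\end{proof}

\begin{lemma}\label{orthogonal}
If $A\to B$ is a $0$-equivalence, then the following square is homotopy cartesian:
\[
\begin{CD}
\Map_*(B,Y)@>>>\Map_*(A,Y)\\
@VVV@VVV\\
\prod_p\Map_*(B,L_pY)@>>>\prod_p\Map_*(A,L_pY).
\end{CD}
\]
\end{lemma}

\begin{proof}
Consider the class of pointed maps $Z\to Z'$ which, in place of $Y\to\prod_pL_pY$, give a homotopy cartesian square. This class is closed under composition and homotopy base change. By Lemma \ref{local} it contains $L_0Y\to L_0\widehat Y$ and the diagonal $B\pi\to\prod_pB\pi$. By (\ref{square}), the map $Y\to\widehat Y$ is a base change of the first. The map $\widehat Y\to\prod_pL_pY$ is a base change of the second.
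\end{proof}

For a pointed connected Kan complex $Z$, let $\red Z\subset Z$ consist of the simplices all of whose vertices are the base point. This is a reduced Kan complex, and the inclusion is a weak homotopy equivalence. Every pointed map from a reduced simplicial set to $Z$ factors through it.

\begin{lemma}\label{onto}
If $Z\to Z'$ is a fibration of pointed connected Kan complexes which is surjective on $\pi_1$, then $\red Z\to\red Z'$ is surjective.
\end{lemma}

\begin{proof}
An $m$-simplex of $\red Z'$ is a pointed map to $Z'$ from the simplex $\Delta^m$ with its vertices identified. That space is equivalent to a wedge of circles, so the map lifts up to pointed homotopy. As $Z\to Z'$ is a fibration, it lifts strictly.
\end{proof}

Now fix $Y\in\mathcal K$. Choose pointed Kan models for the $L_pY$, and factor $Y\to\prod_pL_pY$ as a weak homotopy equivalence $Y\to Y'$ followed by a fibration. Define
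\[
T_n^0=\red\bigl((Y')^{\Delta^n}\bigr),\qquad T_n^p=\red\bigl((L_pY)^{\Delta^n}\bigr).
\]
Each map $(Y')^{\Delta^n}\to(L_pY)^{\Delta^n}$ is a fibration and an isomorphism on $\pi_1$. By Lemma \ref{onto}, $T_n$ is therefore a reduced diagram. As $n$ varies we obtain a simplicial object $T_\bullet$ in reduced diagrams.

\begin{lemma}\label{Tweak}
The maps $\Lambda T_n^0\to E_\Lambda(T_n)$, and the structure maps of $E_\Lambda(T_\bullet)$, are weak equivalences.
\end{lemma}

\begin{proof}
The map $T_n^0\to T_n^p$ is equivalent to $Y\to L_pY$, so it is a $p$-equivalence. The structure maps of each $T_\bullet^v$ are weak homotopy equivalences. Both claims now follow from Proposition \ref{Eweak}.
\end{proof}

\begin{lemma}\label{Tlocal}
The functor $C\mapsto\Hom(C,E_\Lambda(T_\bullet))$ takes weak equivalences of $\mathcal C_\Lambda$ to weak homotopy equivalences.
\end{lemma}

\begin{proof}
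By Theorem \ref{adjoint}, its value on $C$ is $\Hom(\mathbf G(C),T_\bullet)$. For a reduced diagram $S$, the simplicial set $M(S)=\Hom(S,T_\bullet)$ is the pullback
\[
\begin{CD}
M(S)@>>>\Map_*(S^0,Y')\\
@VVV@VVV\\
\prod_p\Map_*(S^p,L_pY)@>>>\prod_p\Map_*(S^0,L_pY).
\end{CD}
\]
The right-hand map is a fibration of Kan complexes, so this is a homotopy pullback.

Let $S\to S'$ be induced by a weak equivalence of coalgebras. By Proposition \ref{invariant}, each $S^v\to S'^{\,v}$ is a $v$-equivalence. By Lemma \ref{orthogonal}, the right-hand map for $S'$ is a homotopy base change of that for $S$. Hence $M(S')\to M(S)$ is a homotopy base change of
\[
\prod_p\Map_*(S'^{\,p},L_pY)\to\prod_p\Map_*(S^p,L_pY).
\]
This is an equivalence by Lemma \ref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may replace $Y$ by the equivalent complex $T_0^0=\red Y'$. Consider the commutative square
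\[
\begin{CD}
|\Hom(X,T^0_\bullet)|@>>>|\Hom(\Lambda X,E_\Lambda(T_\bullet))|\\
@VVV@VVV\\
\Map_{\mathcal K_\infty}(X,T_0^0)@>>>\Map_{(\mathcal C_\Lambda)_\infty}(\Lambda X,E_\Lambda(T_0)).
\end{CD}
\]
Its horizontal maps apply the chains functor and then compose with $\Lambda T^0_n\to E_\Lambda(T_n)$.

The top map is an isomorphism by Theorem \ref{adjoint}, since $\mathbf G(\Lambda X)=\underline X$ and a map $\underline X\to T_n$ is just a map $X\to T_n^0$. We have $\Hom(X,T^0_\bullet)=\Map_*(X,Y')$, which is homotopy invariant in $X$. So the left-hand map is an equivalence by Lemma \ref{resolution}. The right-hand map is an equivalence by Lemmas \ref{resolution}, \ref{Tweak} and \ref{Tlocal}. The bottom map is therefore an equivalence. Since $\Lambda T_0^0\to E_\Lambda(T_0)$ is a weak equivalence, the theorem follows.
\end{proof}

Goerss works with unpointed spaces and ordinary quasi-isomorphisms. The argument gives an integral theorem in that setting as well.

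\begin{theorem}\label{nilpotent}
Give the category of all simplicial objects of $\mathcal V_\Lambda$ the quasi-isomorphisms as weak equivalences. Then the chains functor is fully faithful on the $\infty$-category of spaces all of whose components are nilpotent.
\end{theorem}

\begin{proof}
Replace $\Omega$ by $N$, and $v$-equivalences by $\F_v$-homology equivalences. Lemma \ref{cobar} is no longer needed, and Propositions \ref{invariant} and \ref{Eweak} hold with the same proofs and without the conditions on reducedness and on $\tau$.

Use unpointed mapping spaces and omit $\red$. Let $L_vY$ be the $\F_v$-homology localization, which is formed componentwise, and replace $B\pi$ by the discrete set $\pi_0Y$. The square (\ref{square}) is homotopy cartesian by \cite{DDK}, applied to each component. Lemma \ref{local} becomes the definition of a local space. Discrete sets are local, so Lemma \ref{orthogonal} still holds. In place of Lemma \ref{onto}, use that a Kan fibration which is surjective on $\pi_0$ is surjective. The rest of the proof is unchanged.
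\end{proof}

\section{The image of the chains functor}\label{imagesec}

In this section $\Lambda=\Z$. For $C\in\mathcal C_\Z$, Lemma \ref{special}(i) gives a natural morphism $\Z G^0(C)\to C$, and hence a ring homomorphism $\Z[\tau G^0(C)]\to H_0\Omega C$.

\begin{theorem}\label{image}
An object $C$ of $(\mathcal C_\Z)_\infty$ is equivalent to the chains on a reduced Kan complex if and only if the following hold.

\noindent i) The monoid $\pi=\tau G^0(C)$ is a group, and $\Z[\pi]\to H_0\Omega C$ is an isomorphism.

\noindent ii) For every $v$, the inclusion $\F_vG^v(C)\to C\otimes\F_v$ is a weak equivalence.
\end{theorem}

Both conditions hold for the chains on a reduced Kan complex. By Proposition \ref{invariant} and Lemma \ref{cobar}, they concern functors, and natural maps between functors, which invert weak equivalences. They are therefore preserved by equivalences in $(\mathcal C_\Z)_\infty$, and so are necessary.

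For the converse, assume (i) and (ii) and put $S=\mathbf G(C)$. By Theorem \ref{adjoint} and (ii), the unit $C\to E(S)$ is a weak equivalence over every $\F_v$, and hence over $\Z$. We may thus assume that $C=E(S)$. Reducing (i) modulo $p$ shows that $\F_p[\tau S^0]\to\F_p[\tau S^p]$ is an isomorphism. So $\tau S^v=\pi_1S^v=\pi$ for every $v$. Write $M^v=\pi_2S^v$.

\begin{lemma}\label{pitwo}
The natural map $M^0\otimes\Q\to\bigoplus_pM^p\otimes\Q/\Z_{(p)}$ is surjective.
\end{lemma}

\begin{proof}
By (i), $\Z[\pi]$ is a module over $\Omega C$. Normalize (\ref{defE}) and tensor it with $\Z[\pi]$. By (a) of \S\ref{weaksec}, this gives an exact sequence of complexes
\[
0\to NC\otimes_\iota\Z[\pi]\to N(\Q\widetilde S^0)\to\bigoplus_pN\bigl((\Q/\Z_{(p)})\widetilde S^p\bigr)\to0 .
\]
By the Hurewicz theorem, the map in the statement is the one induced on $H_2$ by the surjection. It therefore suffices to show that $H_1(NC\otimes_\iota\Z[\pi])=0$.

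Let $I$ be the kernel of $\Omega C\to H_0\Omega C=\Z[\pi]$. Since $H_1(NC\otimes_\iota\Omega C)=0$, the group in question injects into $H_0(NC\otimes_\iota I)$. This is a quotient of $H_0(I)$, which is zero.
\end{proof}

Let $Z$ be the homotopy fibre product over $B\pi$ of the spaces $L_pS^p$. The maps $S^0\to S^p$ give a map $S^0\to Z$. Define $Y$ to be the homotopy pullback of
\[
L_0S^0\to L_0Z\leftarrow Z .
\]
Then $S^0\to Z$ factors through $Y$.

\begin{lemma}\label{glue}
The space $Y$ is connected. The map $S^0\to Y$ is a $0$-equivalence, and each $Y\to L_pS^p$ is a $p$-equivalence.
\end{lemma}

\begin{proof}
The fibre $F$ of $Y\to B\pi$ is a homotopy pullback of simply connected spaces, so it is connected. By the Mayer--Vietoris sequence, $\pi_1F$ is the cokernel of
\[
M^0\otimes\Q\to\pi_2Z\otimes\Q/\Z .
\]
Now $\pi_2Z=\prod_p\pi_2L_pS^p$. The factors indexed by primes other than $p$ are uniquely $p$-divisible. The map $M^p\to\pi_2L_pS^p$ is an isomorphism modulo each power of $p$, by the Hurewicz theorem. Hence
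\[
\pi_2Z\otimes\Q/\Z=\bigoplus_pM^p\otimes\Q/\Z_{(p)},
\]
and $\pi_1F=0$ by Lemma \ref{pitwo}. Thus $\pi_1Y=\pi$ and $F=\widetilde Y$.

Tensoring the Mayer--Vietoris sequence with $\Q$ shows that $Y\to L_0S^0$ is a $0$-equivalence. Hence so is $S^0\to Y$.

The homotopy fibre of $Y\to Z$ is that of a map between simply connected rational spaces. It is therefore connected and nilpotent with rational homotopy groups, and so is $\F_p$-acyclic. The homotopy fibre of $Z\to L_pS^p$ is simply connected with uniquely $p$-divisible homotopy groups, so it too is $\F_p$-acyclic. By the Serre spectral sequence, applied to universal covers, both maps are $p$-equivalences.
\end{proof}

Choose pointed Kan models in which $S^0\to\prod_pL_pS^p$ factors strictly as a map $S^0\to Y$ followed by a fibration. By Lemma \ref{onto}, the complexes $T^0=\red Y$ and $T^p=\red L_pS^p$ form a reduced diagram $T$. We have maps of diagrams
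\[
S\to T\leftarrow\underline{T^0},
\]
which by Lemma \ref{glue} are $v$-equivalences at each $v$. Proposition \ref{Eweak} now gives weak equivalences $C\to E(T)\leftarrow\Z T^0$. This proves Theorem \ref{image}.

\begin{remark}
At a prime $p$, condition (ii) can be read off from the homology of the cobar construction. The duals of the Frobenius maps of finite-dimensional $\F_p$-algebras define a natural endomorphism $V$ of $C\otimes\F_p$. It satisfies $V\rho=\rho$, and $V^jc=\rho(c)$ for $j$ large, depending on $c$. Hence $\rho$ acts as the identity on $H_*\Omega(C\otimes\F_p)$ if and only if $V$ does. So (ii) holds at $p$ precisely when $V$ acts as the identity on these homology groups.
\end{remark}

\section{Non-split coalgebras}\label{nonsplitsec}

Let $\mathcal F$ be the category of all connected flat simplicial coalgebras over $\Z$, with the same weak equivalences as before.

\begin{theorem}\label{notfull}
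The chains functor $\mathcal K_\infty\to\mathcal F_\infty$ is not full. For $X=K(\F_2,2)$ and $Y=K(\F_2,3)$ there is a morphism $\Z X\to\Z Y$ in the homotopy category of $\mathcal F$ which is not induced by a map $X\to Y$.
\end{theorem}

The extra morphism comes from the Frobenius of the residue field, as do the extra morphisms in \cite{Ma}. The work lies in realizing it by a flat coalgebra over $\Z$.

Let $A=\Z_{(2)}[\omega]$, where $\omega$ is a primitive cube root of unity. This is a Galois extension of $\Z_{(2)}$ with group $\Gamma=\{1,\phi\}$, and $\phi$ reduces to the Frobenius of $A/2=\F_4$. For a $\Gamma$-set $T$ with a fixed base point $t_0$, let $\Gamma$ act diagonally on $A[T]$ and put
\[
D(T)=\{c\in A[T]^\Gamma:\epsilon(c)\in\Z\}.
\]

\begin{lemma}\label{twist}
The group $D(T)$ is a flat coalgebra over $\Z$. We have $D(T)\otimes A=A[T]$, and $D(T)\otimes\F_\ell=\F_\ell$ for odd primes $\ell$. The Frobenius acts on $G(D(T)\otimes\overline\F_2)=T$ by $\phi$.
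\end{lemma}

\begin{proof}
By Galois descent, $A[T]^\Gamma$ is a flat $\Z_{(2)}$-coalgebra whose extension to $A$ is $A[T]$. Under this identification the action of $\Gamma$ on scalars becomes the diagonal action. Let $I$ be the kernel of the counit of $A[T]^\Gamma$. Then $D(T)=\Z t_0\oplus I$, where $I$ is a $\Z_{(2)}$-module and
\[
\Delta I\subset t_0\otimes I+I\otimes t_0+I\otimes I .
\]
All the assertions follow.
\end{proof}

Let $P$ be the complex of $\F_2[\Gamma]$-modules with $P_3=\F_2[\Gamma]e$ free of rank one, $P_2=\F_2x$ trivial, and $de=x$. Put $y=e+\phi e$. The subcomplexes $\F_2x$ and $\F_2y$ are fixed by $\Gamma$, and the inclusion of the second is a quasi-isomorphism. The Dold--Kan correspondence turns the two inclusions into equivariant maps of reduced Kan complexes
\[
X\to T\leftarrow Y,
\]
where $\Gamma$ acts trivially on $X$ and $Y$, and the second map is a weak homotopy equivalence. We obtain morphisms $\Z X\to D(T)\leftarrow\Z Y$ in $\mathcal F$.

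\begin{lemma}
The morphism $\Z Y\to D(T)$ is a weak equivalence.
\end{lemma}

\begin{proof}
Over $\Q(\omega)$ and over $\F_4$ it becomes the map of chains induced by $Y\to T$. Over $\F_\ell$, for $\ell$ odd, it becomes the map induced by the $\ell$-equivalence from $Y$ to a point. By Lemma \ref{cobar} it is a weak equivalence over every $\F_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{notfull}]
Let $\alpha\colon\Z X\to\Z Y$ be the morphism represented by this zigzag. For $C\in\mathcal F$, the Frobenius $\phi$ acts on the simplicial set $G(C\otimes\overline\F_2)$. Let $B(C)$ be the cone of $\phi-1$ on the normalized $\F_2$-chains of this simplicial set. We write its elements as $a+\sigma b$, with
\[
d(\sigma b)=(\phi-1)b+\sigma\,db .
\]
Coalgebras over $\overline\F_2$ are split, so the proof of Proposition \ref{invariant} shows that $G(-\otimes\overline\F_2)$ takes weak equivalences to $2$-equivalences. Hence $H_3B$ is a functor on the homotopy category of $\mathcal F$.

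The element $x$ is a $2$-simplex of $X$ with degenerate faces, so it gives a class $\sigma[x]\in H_3B(\Z X)$. Every map $X\to Y$ kills this class, since $Y$ has no nondegenerate $2$-simplices.

On the other hand, $T$ is a simplicial $\F_2$-vector space, and the linear extension $\F_2T\to T$ of the identity is equivariant. It induces a map from $B(D(T))$ to the cone of $\phi-1$ on $P$, which sends $\sigma[x]$ to $\sigma x$. The only nonzero boundary of degree $3$ in this cone is
\[
d(\sigma e)=d(\sigma\phi e)=y+\sigma x .
\]
So $\sigma x$ is not a boundary, and $\alpha$ does not kill $\sigma[x]$. Thus $\alpha$ is not induced by a map of spaces.
\end{proof}

Over $\mathcal O$ every coalgebra is split, so no such example can occur among the locally finite ones. We do not know whether local finiteness, which is automatic over $\Z$, can be dropped over $\mathcal O$. Taking $\Lambda=\Z$ and $\Lambda=\mathcal O$ in Theorem \ref{main}, and using Theorem \ref{image}, we obtain:

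\begin{corollary}
The $\infty$-category of pointed connected spaces is equivalent to the full subcategory of $(\mathcal C_\Z)_\infty$ defined by conditions (i) and (ii) of Theorem \ref{image}. It also embeds fully faithfully in the $\infty$-category of all connected, locally finite, flat simplicial cocommutative coalgebras over $\mathcal O$.
\end{corollary}

\end{document}
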